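\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{problem}[question]{Problem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm d}
\newcommand{\ha}{\tfrac12}
\newcommand{\Ei}{\mathcal E}
\newcommand{\Gi}{\mathcal G}
\newcommand{\Ri}{\mathcal R}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Frozen percolation with thawing is exactly solvable\\ and exists on $\Z^d$ for all $d\geq3$}
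\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
In frozen percolation and in the forest fire model, edges open at rate one and
a cluster is taken out of play at the moment it becomes infinite. It is not
known whether either process can be defined on $\Z^d$ for any $d\geq3$. We
solve this problem for a model that lies between the two, in which a frozen
vertex thaws after a period equal to its age at freezing. We show that the
process exists on the nearest-neighbour lattice $\Z^d$ for every $d\geq3$, and
on every transient transitive graph. On $\Z^d$ it arises as a limit of finite
systems with lightning and is critical at every fixed time. In three
dimensions, the cluster of the origin has at least $k$ vertices with
probability $k^{-1/5+o(1)}$. These results come from an exact solution: on
every finite graph, and for all lightning rates, the ages in the stationary
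state of this irreversible dynamics are distributed as a solid-on-solid
surface. The existence problems for the two original models remain open.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Frozen percolation with thawing}\label{S:model}

In the frozen percolation process of Aldous \cite{Ald00}, the edges of a graph
open at independent random times and a cluster stops growing for good once it
is infinite. In the forest fire model, an infinite cluster is erased and its
vertices start afresh. A cluster becomes infinite because of events that take
place arbitrarily far away, so it is not clear that these rules define a
process. On $\Z^2$, starting from the empty configuration, they do not
\cite{BT01,KMS15}. On $\Z^d$ with $d\geq3$ both existence problems are open;
see \cite[Section~1.7]{RST21} and \cite[Section~2.1]{RSY26}.

We study an intermediate rule: \emph{a vertex that freezes stays frozen for as
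long as it had been available, and then starts afresh.} To make this precise,
let $G=(V,E)$ be a locally finite graph and let $\Pi=(\Pi_e)_{e\in E}$ be
independent Poisson point sets of intensity one on $\R$. Their points are the
\emph{activation times} of the edges. A \emph{schedule} is a locally finite
subset of $\R$ that is unbounded above and below. Suppose each vertex $x$ has a
schedule $B_x$, whose points we call its \emph{thawing times}. The interval
between consecutive points $b<b'$ of $B_x$ is a \emph{cycle}, and its midpoint
$z=(b+b')/2$ is a \emph{freezing time}. We write $T_x$ for the set of freezing
times of $x$ and set
\begin{equation}
\phi_x(t):=\begin{cases}t-b&\text{if }t\in[b,z),\\ t-b'&\text{if }t\in[z,b').\end{cases}
\end{equation}
If $\phi_x(t)\geq0$, then $x$ is \emph{available} and $\phi_x(t)$ is its
\emph{age}. Otherwise $x$ is \emph{frozen}. Thus $\phi_x$ increases at unit
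speed and changes into $-\phi_x$ at each freezing time. An edge is \emph{open}
if its endvertices are available and it has been activated since they both
thawed. The set of edges that are open just before time $t$ is
\begin{equation}\label{Odef}
O_t:=\big\{e=\{x,y\}\in E:\ \Pi_e\cap\big(t-(\phi_x(t-)\wedge\phi_y(t-)),\,t\big)\neq\emptyset\big\},
\end{equation}
where $(a,b):=\emptyset$ if $a\geq b$. Our main result says that the schedules
can be chosen so that clusters freeze exactly when they become infinite.

\begin{theorem}[Existence]\label{T:exist}
Let $G$ be the nearest-neighbour lattice $\Z^d$ with $d\geq3$, or more
generally any connected, locally finite, vertex-transitive and transient graph.
Then $\Pi$ can be coupled to random schedules $B=(B_x)_{x\in V}$ such that:
\begin{enumerate}
\item Almost surely, for all $x\in V$ and $t\in\R$, one has $t\in T_x$ if and
only if $x$ lies in an infinite cluster of $O_t$.
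\item The law of $(\Pi,B)$ is invariant under time shifts. If $G=\Z^d$, it is
also invariant under automorphisms of $G$.
\item For each $t$, the activation times after $t$ are independent of the pair
formed by $(\phi(s))_{s\leq t}$ and the activation times up to $t$.
\end{enumerate}
\end{theorem}

In particular, every vertex joins an infinite cluster infinitely often.
Theorem~\ref{T:exist} is proved in Subsection~\ref{S:exist}.

\subsection{The stationary law on finite graphs}\label{S:finite}

On a finite graph, freezing is triggered by lightning, as in
\cite{DS92,Rat09,RT09}. Let $G=(V,E)$ be finite and let $(\la_x)_{x\in V}$ be
nonnegative \emph{lightning rates}. We always assume that each connected
component contains a vertex with $\la_x>0$. A state is a pair $(\phi,\om)$,
where $\phi\in\R^V$ and $\om$ is a set of open edges between available
vertices. The evolution is as follows.
\begin{itemize}
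\item Each $\phi_x$ increases at unit speed.
\item At the times in $\Pi_e$, the edge $e$ is added to $\om$ if both its
endvertices are available.
\item Independently, lightning strikes each $x$ at rate $\la_x$. If $x$ is
available, then $\phi_y$ is replaced by $-\phi_y$ for all $y$ in the open
cluster of $x$, and the edges of this cluster are removed from $\om$.
\end{itemize}
This Markov process is not reversible, since edges open one by one and close a
cluster at a time. Its invariant law can nevertheless be written down. Let
\begin{equation}\label{Hdef}
H(\phi):=\ha\sum_{\{x,y\}\in E}|\phi_x-\phi_y|+\sum_{x\in V}\la_x|\phi_x|,
\qquad\mu(\di\phi):=\frac1Z e^{-H(\phi)}\di\phi,
\end{equation}
where $Z$ normalises $\mu$. This is the real-valued \emph{solid-on-solid}
measure. Let $\pi$ be the law of $(\phi,\om)$ when $\phi$ has law $\mu$ and,
given $\phi$, each edge $\{x,y\}$ belongs to $\om$ independently with
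probability $1-\exp(-(\phi_x\wedge\phi_y)^+)$. Let $p_x$ be the density of
$\phi_x$ under $\mu$.

\begin{theorem}[Exact solution]\label{T:stat}
For every finite graph and all lightning rates, $\pi$ is an invariant law. In
the corresponding stationary process, $x$ freezes at an age greater than
$a\geq0$ at rate $p_x(a)$. If all $\la_x$ are positive, then from every initial
state the law of the process converges to $\pi$ in total variation.
\end{theorem}

Theorem~\ref{T:stat} is proved in Section~\ref{S:stat}. We run the stationary
process for all $t\in\R$. It is then described by a pair $(\Pi,B)$ as in
Subsection~\ref{S:model}, with $\om_{t-}=O_t$.

\subsection{Self-organised criticality}\label{S:SOC}

Let $G$ be an infinite connected graph of bounded degree with a fixed vertex
$o$. An \emph{approximating sequence} consists of finite graphs $G_n$ with
lightning rates $\la^n$ such that each ball around $o$ in $G_n$ coincides with
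the same ball in $G$ for large $n$, and $\la^n_x\to0$ for each vertex $x$ of
$G$. We write $(\Pi^n,B^n)$ for the stationary process on $G_n$. Convergence of
these processes means joint convergence in law of the point sets $\Pi^n_e$ and
$B^n_x$, viewed as counting measures with the vague topology.

On tori, the lightning rate need not be tuned. It suffices that a given vertex
is struck rarely and the torus as a whole is struck often.

\begin{theorem}[Limits of finite systems]\label{T:torus}
Let $d\geq3$ and let $G_n=(\Z/n\Z)^d$, with a constant lightning rate $\la_n$
such that $n^{-d}\ll\la_n\ll1$. Then every subsequence of $(\Pi^n,B^n)$ has a
convergent subsequence, and every limit has properties (i)--(iii) of
Theorem~\ref{T:exist}.
\end{theorem}

Consider any such limit. Let $K$ be the open cluster of the origin at time
zero, with $K:=\emptyset$ if the origin is frozen. Let $K^h$ be the cluster
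that the origin would have at time $h>0$ if all freezing were suspended from
time zero on. Write $\La_R:=[-R,R]^d\cap\Z^d$. Throughout, $c$ and $C$ are
positive constants that depend only on $d$ and may change from line to line.

\begin{theorem}[Criticality]\label{T:crit}
For every limit in Theorem~\ref{T:torus} and all integers $R,k\geq2$:
\begin{enumerate}
\item $K$ is a.s.\ finite, while $\P[|K^h|=\infty]=\P[|\phi_0(0)|<h]$ for all
$h>0$. For $h\leq1$, this probability lies between $ch$ and $Ch$.
\item $cR^2\leq\E|K\cap\La_R|\leq CR^2$.
\item $\P[K\not\subset\La_R]\geq cR^{-(d-2)/2}$ and
$\P[|K|\geq k]\leq Ck^{-(d-2)/(2d)}$.
\item If $d=3$, then $\P[K\not\subset\La_R]\leq CR^{-1/2}(\log R)^{1/2}$ and
\[
c\,k^{-1/5}(\log k)^{-1/10}\leq\P[|K|\geq k]\leq C\,k^{-1/5}(\log k)^{2/5}.
\]
\end{enumerate}
\end{theorem}

Part (i) says that the system sits exactly at its percolation threshold. The
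exponent $1/5$ in (iv) differs from the mean field value $1/2$ found on trees
and complete graphs \cite{Ald00,Rat09,RT09}. Transience is necessary for our
construction, since on recurrent graphs the freezing disappears in the limit.

\begin{proposition}[Recurrent graphs]\label{P:rec}
If $G$ is recurrent, then along every approximating sequence the rate at which
a given vertex freezes tends to zero. On $(\Z/n\Z)^2$, with a sufficiently
small constant lightning rate $\la\geq1/n$, this rate lies between
$c(\log1/\la)^{-1/2}$ and $C(\log1/\la)^{-1/2}$.
\end{proposition}

These three results are proved in Subsections~\ref{S:exist}, \ref{S:crit} and
\ref{S:rec}.

\subsection{Discussion}

\subsubsection*{Frozen percolation and forest fires on infinite graphs}

Aldous \cite{Ald00} constructed frozen percolation on regular trees by solving
a recursive distributional equation. R\'ath, Swart and Terpai \cite{RST21}
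proved that on the 3-regular tree his process is not a function of the
activation times. They also classified the solutions of the recursive equation
and noted that these consist of periods of growth and of recovery that have
equal length. That observation concerns the system as a whole. Our thawing rule
imposes the same symmetry on each vertex separately.

On $\Z^d$, forest fires with a positive lightning rate exist \cite{Dur06} and
have a stationary law \cite{Sta12}. For the model without lightning, it is
shown in \cite{ADKS15} that the planar obstruction of \cite{KMS15} is absent in
high dimensions. A version with site-dependent rates exists on the half-line
\cite{BT01}. To our knowledge, Theorem~\ref{T:exist} is the first construction
on a nearest-neighbour lattice $\Z^d$ of a process in which clusters grow by
independent activations and are removed at the moment they become infinite.

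We stress that it does not settle the existence of Aldous' process or of the
forest fire without a recovery period. Our proofs need both the precise thawing
rule and stationarity. There is, however, a direct link. Suppose all vertices
start with age zero, and let $t_{\rm c}$ be the time at which ordinary
percolation becomes critical. Then nothing thaws before time $2t_{\rm c}$, and
until then our rules are those of Aldous.

\begin{problem}
Construct frozen percolation with thawing on $\Z^d$, $d\geq3$, started from
$\phi\equiv0$.
\end{problem}

The question answered on the tree in \cite{RST21} can now be asked on the
lattice.

\begin{question}
For the process in Theorem~\ref{T:exist} and $t>0$, is $\phi(t)$ a measurable
function of $\phi(0)$ and $\Pi$?
\end{question}

\subsubsection*{Random surfaces and cluster algorithms}

Several ingredients of our proofs are known. For the mean field forest fire,
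Crane, R\'ath and Yeo \cite{CRY21} showed that edges are conditionally
independent given the ages, with probabilities of the same form as in $\pi$.
The clusters of $\pi$ are the positive clusters of the reflection algorithm for
random surfaces \cite{EHMPS91}, and the sign symmetry in Lemma~\ref{L:signs} is
a case of the general theory in \cite{CP20}. Balancing a deterministic drift
against reflections is the principle behind event-chain and zig-zag samplers
\cite{BKW09,BFR19}. Localisation of the solid-on-solid surface for $d\geq3$
goes back to \cite{BFL82}. We use its representation as a mixture of Gaussian
fields, as in \cite{BS12,AW23,Sel24}. What is new is that the growth and
freezing of clusters preserves this surface measure, and that this leads to a
solution of the freezing rule in infinite volume.

\subsubsection*{Critical exponents}

The exponents in Theorem~\ref{T:crit}~(i), (ii) and (iv) are those of the sign
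clusters of the Gaussian free field on the metric graph
\cite{Lup16,DW20,DPR23}. For that model, the exponent $1/5$ is established
without logarithms in \cite{CD24,DPR24}. Our Lemmas~\ref{L:reflect} and
\ref{L:tail} are non-Gaussian analogues of results in \cite{DW20,DPR23} on the
capacity of a sign cluster. For the model of Drossel and Schwabl \cite{DS92},
the three-dimensional exponents have been estimated by simulation \cite{CDS94}.

\begin{question}
Do other recovery rules on $\Z^3$, including that of Drossel and Schwabl, also
lead to the exponent $1/5$?
\end{question}

\subsubsection*{Outline}

Section~\ref{S:stat} contains the proof of Theorem~\ref{T:stat}. In
Section~\ref{S:est} we derive estimates for $\pi$ that are uniform in the graph
and the lightning rates. The remaining results are proved in
Section~\ref{S:inf}.

\section{The stationary law}\label{S:stat}

\subsection{Main line of the proof}

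In this section and the next, $G$ is finite. For $S\subset V$, let $E(S)$ be
the set of edges with both ends in $S$ and let $\la(S):=\sum_{x\in S}\la_x$. We
write $A$ and $F$ for the sets of available and frozen vertices of $\phi$. For
$e=\{x,y\}$, set
\[
m^+_e(\phi):=(\phi_x\wedge\phi_y)^+,\qquad m^-_e(\phi):=m^+_e(-\phi),\qquad
\ga_x:=\la_x+\ha\deg(x).
\]
Checking the possible signs, one finds that
\begin{equation}\label{key}
\ha|\phi_x-\phi_y|=\ha|\phi_x|+\ha|\phi_y|-m^+_e-m^-_e.
\end{equation}
It follows that $e^{-H}=\prod_xe^{-\ga_x|\phi_x|}\prod_ee^{m^+_e+m^-_e}$. With
respect to Lebesgue measure times counting measure on $\R^V\times2^E$, the law
$\pi$ therefore has density
\begin{equation}\label{rho}
\rho(\phi,\om)=\frac1Z\prod_{x\in V}e^{-\ga_x|\phi_x|}
\prod_{e\in\om}\big(e^{m^+_e}-1\big)\prod_{e\in E}e^{m^-_e}.
\end{equation}
This function is locally Lipschitz in $\phi$ and vanishes unless
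$\om\subset E(A)$.

Activations and lightning strikes together occur at the constant rate
$\kappa:=|E|+\la(V)$. Let $J$ be the Markov kernel that chooses one such event
with probability proportional to its rate and applies it, possibly without
effect. Let $\rho J$ be the density of $\pi J$, and let
$D\rho(\phi,\om):=\frac{\di}{\di s}\rho(\phi+s,\om)|_{s=0}$, where $s$ is added
to all coordinates. The theorem follows from two lemmas.

\begin{lemma}[Balance equation]\label{L:balance}
One has $\kappa\,\rho J=\kappa\rho+D\rho$ almost everywhere.
\end{lemma}

\begin{lemma}[A common lower bound]\label{L:lower}
If all $\la_x$ are positive, then there is a nonzero measure $\nu$ such that
for every initial law, the law of the process at all sufficiently large times
is at least $\nu$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:stat}]
Let $U_s$ be the kernel that maps $(\phi,\om)$ to $(\phi+s,\om)$. By
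Lemma~\ref{L:balance}, the derivative of
$s\mapsto e^{-\kappa s}\rho(\phi-s,\om)$ is
$-\kappa e^{-\kappa s}(\rho J)(\phi-s,\om)$. Integrating gives
\[
\pi=e^{-\kappa t}\pi U_t+\int_0^t\kappa e^{-\kappa s}\,\pi JU_s\,\di s.
\]
Let $\pi_t$ be the law at time $t$ of the process started in $\pi$.
Conditioning on the time of the last event before $t$, we get
\[
\pi_t=e^{-\kappa t}\pi U_t+\int_0^t\kappa e^{-\kappa s}\,\pi_{t-s}JU_s\,\di s.
\]
Hence $\|\pi_t-\pi\|\leq\kappa\int_0^t\|\pi_s-\pi\|\,\di s$ in total variation,
and $\pi_t=\pi$ by Gronwall's lemma.

In the stationary process, $|\phi_x(t)|$ cannot tend to infinity as
$t\to\pm\infty$. The freezing times of $x$ are thus unbounded in both
directions, and its thawing times form a schedule. Let $w(a)$ be the rate at
which $x$ freezes at an age greater than $a$. In a cycle of length $2a'$, the
age crosses $(0,a')$ once and at unit speed, so
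$\P[\phi_x\in I]=\int_Iw(a)\,\di a$ for each interval $I\subset(0,\infty)$. The
function $w$ is right-continuous, and $p_x$ is continuous because $H$ is
Lipschitz. Hence $w=p_x$ on $[0,\infty)$.

Finally, the total variation distance between the laws of two copies of the
process is nonincreasing in time. Apply Lemma~\ref{L:lower} to the normalised
positive and negative parts of their difference. This shows that the distance
eventually shrinks by a factor $1-|\nu|$, where $|\nu|$ is the mass of $\nu$.
Iterating, we see that it tends to zero.
\end{proof}

\subsection{The balance equation}

\begin{proof}[Proof of Lemma~\ref{L:balance}]
We may assume that no coordinate of $\phi$ is zero. We may also assume that
$\om\subset E(A)$, since otherwise both sides vanish. We differentiate the three
products in (\ref{rho}). The logarithmic derivative of the first is
\[
\sum_{x\in F}\ga_x-\sum_{x\in A}\ga_x=\la(F)-\la(A)+|E(F)|-|E(A)|,
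\]
because the edges between $A$ and $F$ cancel. The logarithmic derivative of the
third is $-|E(F)|$. In the second, each factor has derivative
$e^{m_e^+}=(e^{m^+_e}-1)+1$. Hence
\begin{equation}\label{Drho}
D\rho(\phi,\om)=\big(\la(F)-\la(A)-|E(A)\setminus\om|\big)\rho(\phi,\om)
+\sum_{e\in\om}\rho(\phi,\om\setminus\{e\}).
\end{equation}

The state $(\phi,\om)$ can result from an event without effect, from the
opening of an edge, or from a freezing. In the last case, the cluster that
froze is a connected subgraph $(S,\xi)$ of $G$ with $S\subset F$. The previous
state was then $(\phi^S,\om\cup\xi)$, where $\phi^S$ is obtained by changing
the signs on $S$. As $\phi\mapsto\phi^S$ preserves Lebesgue measure,
\begin{equation}\label{rhoJ}
\begin{split}
\kappa(\rho J)(\phi,\om)={}&\big(\kappa-\la(A)-|E(A)\setminus\om|\big)\rho(\phi,\om)
+\sum_{e\in\om}\rho(\phi,\om\setminus\{e\})\\
&+\sum_{(S,\xi)}\la(S)\,\rho(\phi^S,\om\cup\xi).
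\end{split}
\end{equation}
By (\ref{Drho}), it remains to show that the last sum is $\la(F)\rho(\phi,\om)$.

We have $m^+_e(\phi^S)=m^+_e(\phi)$ for $e\in\om$ and
$m^+_e(\phi^S)=m^-_e(\phi)$ for $e\in\xi$. Also, $m^-_e(\phi^S)$ is zero if $e$
meets $S$ and equals $m^-_e(\phi)$ otherwise. Therefore
\begin{equation}
\rho(\phi^S,\om\cup\xi)=\rho(\phi,\om)\prod_{e\in\xi}\big(1-e^{-m^-_e(\phi)}\big)
\prod_{e\notin\xi,\ e\cap S\neq\emptyset}e^{-m^-_e(\phi)}.
\end{equation}
Consider an auxiliary percolation on the frozen vertices, in which edges are
present independently with probabilities $1-e^{-m^-_e(\phi)}$. The factor
multiplying $\rho(\phi,\om)$ is the probability that $(S,\xi)$ is one of its
clusters. These clusters partition $F$, so the sum of $\la(S)$ over them is
always $\la(F)$. Taking expectations proves the claim.
\end{proof}

\subsection{Convergence to equilibrium}

\begin{proof}[Proof of Lemma~\ref{L:lower}]
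Fix an initial state, a vertex $x$, and $L>0$, and let
$t\geq L\vee3|\phi_x(0)|$. If $\phi_x(t)>L$, then no lightning struck $x$
during $(t-L,t]$. If $\phi_x(t)<-L$, then $x$ last froze at some time $t-s>0$,
at an age $a>s+L$. Since $s<a\leq|\phi_x(0)|+t-s$, we have
$t-s\geq|\phi_x(0)|$ and hence $t-s\geq a/2$. So at time $t-s$ lightning struck
some vertex, and $x$ was not struck in the preceding period of length
$(s+L)/2$. It follows that
\[
\P[|\phi_x(t)|>L]\leq e^{-\la_xL}+\la(V)\int_0^\infty e^{-\la_x(s+L)/2}\,\di s.
\]
We can therefore fix $L$ such that for every initial law,
$\P[\max_x|\phi_x(t)|\leq L]\geq\ha$ for all large $t$.

Now start from any state with $\max_x|\phi_x|\leq L$. With a positive
probability that does not depend on this state, no event occurs during $[0,L]$,
and during $(L,L+1]$ every vertex is struck and no edge is activated. The
result is a state $(\psi,\emptyset)$ with $\max_x|\psi_x|\leq L':=2L+1$.
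Suppose that in the next period of length $3L'+1$ no edge is activated and each
$x$ is struck exactly once, a time $u_x\in(L',3L'+1)$ into the period. The
final value at $x$ is then $3L'+1-\psi_x-2u_x$, which covers $(-1,1)$ as $u_x$
varies. So the final law is at least a fixed multiple of Lebesgue measure on
$(-1,1)^V\times\{\emptyset\}$. The Markov property completes the proof.
\end{proof}

\section{Estimates for the stationary law}\label{S:est}

\subsection{Outline and notation}

The obstacle to an infinite volume limit is that a vertex might spend a
positive fraction of its time in clusters that are very large, yet too small to
be struck. Such clusters would be infinite and unfrozen in the limit.
Lemma~\ref{L:tail} rules this out, provided the surface fluctuates little on a
large set on which it is forced to be constant. The necessary variance bounds
are Lemmas~\ref{L:var} and \ref{L:torus}. Lemma~\ref{L:parts} supplies bounds
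in the other direction.

Add a vertex $\partial$ to $G$, with $\phi_\partial:=0$, and join it to each
$x$ with $\la_x>0$. Give this edge the weight $\beta_e:=\la_x$ and give the
edges in $E$ the weight $\beta_e:=\ha$. After orienting the edges, we can write
$H(\phi)=\sum_e\beta_e|\nabla_e\phi|$, where $\nabla_e\phi$ is the increment of
$\phi$ along $e$. Parallel edges are allowed throughout this section. We set
$\ip f\phi:=\sum_xf_x\phi_x$ and $\sig_x:=\sgn\phi_x$.

For $\emptyset\neq S\subset V$, let $\mu_S$ be the probability measure with
density proportional to $e^{-H}$ on the space of functions that are constant on
$S$. It is the measure (\ref{Hdef}) for the graph in which $S$ is contracted to
a point. Let $p_S$ and $v(S)$ be the density and the variance of the common
value on $S$. Note that $\mu_{\{x\}}=\mu$.

Since $H$ is even and convex, every nonzero linear functional $X$ has an even
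log-concave density under $\mu_S$ \cite{Pre73}. So $p_S$ is nonincreasing on
$[0,\infty)$, and $\E|X|^j\leq C(\E X^2)^{j/2}$ for $j=3,4$, with a universal
constant \cite{Bor74}. Changing $\phi_x$ by $a$ changes $H$ by at most
$\ga_x|a|$. Also, a density bounded by $M$ has variance at least $1/(12M^2)$.
Hence
\begin{equation}\label{dens}
p_x(0)e^{-\ga_x|a|}\leq p_x(a)\leq p_x(0)\leq\ha\ga_x,\qquad
p_S(0)\geq\big(12\,v(S)\big)^{-1/2}.
\end{equation}

\subsection{Reflections}

For $h\in\R$, open the edges independently with probabilities
$1-e^{-m^+_e(\phi+h)}$, where $\phi$ has law $\mu$. Let $K^h_x$ be the vertex
set of the cluster of $x$, or the empty set if $\phi_x+h<0$. Thus $K_x:=K^0_x$
is the open cluster of $x$ under $\pi$. Set $r_h(S):=p_S(h)/p_S(0)\leq1$.

\begin{lemma}[Effect of a shift]\label{L:reflect}
For $h\geq0$ and every connected set $S\ni x$,
\begin{equation}\label{shift}
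\P[K_x=S]\,r_h(S)\leq\P[K^h_x=S]\leq e^{2h\la(S)}\,\P[K_x=S]\,r_h(S).
\end{equation}
Moreover,
\begin{equation}\label{sumrule}
\sum_{S\ni x}\P[K_x=S]\,r_h(S)=\P[\phi_x>h].
\end{equation}
\end{lemma}

\begin{proof}
Let first $h\in\R$ be arbitrary. The field $\psi:=\phi+h$ has density
\[
Z^{-1}\exp\Big(-\ha\sum_{\{y,z\}\in E}|\psi_y-\psi_z|-\sum_y\la_y|\psi_y-h|\Big).
\]
We have $K^h_x=S$ if and only if $\psi\geq0$ on $S$, the open edges in $E(S)$
connect $S$, and all edges $e=\{y,z\}$ with $y\in S$, $z\notin S$ are closed.
By (\ref{key}), such a boundary edge contributes the factor
\[
e^{-|\psi_y-\psi_z|/2}\,e^{-m^+_e(\psi)}=e^{-\psi_y/2}\,e^{-|\psi_z|/2}.
\]
The integral over $\psi$ therefore factorises, and the vertices outside $S$
behave as if $\psi$ were zero on $S$. Multiplied by $e^{-\la(S)|h|}$, the
outside integral is the integral of $e^{-H}$ over the functions $\phi$ that
equal $-h$ on $S$. This is a constant multiple of $p_S(h)$. Consequently
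\[
\P[K^h_x=S]=p_S(h)\int_{[0,\infty)^S}w_S(\psi)
\exp\Big(-\sum_{y\in S}\la_y\big(|\psi_y-h|-|h|\big)\Big)\di\psi
\]
for a function $w_S\geq0$ that does not depend on $h$.

If $h\geq0$, then $|\psi_y-h|-|h|$ lies between $\psi_y-2h$ and $\psi_y$, which
gives (\ref{shift}). If $h\leq0$, then it equals $\psi_y$, so
$\P[K^h_x=S]=\P[K_x=S]\,r_{|h|}(S)$. The sum of the left-hand side over $S$ is
$\P[\phi_x\geq|h|]$, which gives (\ref{sumrule}).
\end{proof}

\begin{lemma}[Tail bound]\label{L:tail}
For all $u>0$, one has
$\P[K_x\neq\emptyset,\ v(K_x)\leq u]\leq\ga_x\sqrt{5u}$.
\end{lemma}

\begin{proof}
Let $h:=\sqrt{5u}$. If $r_h(S)>\ha$, then by (\ref{dens})
\[
v(S)\geq\ha p_S(0)\int_{-h}^ha^2\,\di a\geq\tfrac13h^3\big(12\,v(S)\big)^{-1/2},
\]
so $v(S)\geq108^{-1/3}h^2>u$. Using (\ref{sumrule}) and (\ref{dens}), we get
\[
\ha\P[K_x\neq\emptyset,\ v(K_x)\leq u]
\leq\sum_{S\ni x}\P[K_x=S]\big(1-r_h(S)\big)=\P[0\leq\phi_x\leq h]\leq\ha\ga_xh.
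\qedhere
\]
\end{proof}

It is useful to add to $\om$ the auxiliary percolation from the proof of
Lemma~\ref{L:balance}. Given $\phi$, let $\eta$ contain each $e\in E$
independently with probability $1-e^{-m^+_e-m^-_e}$. Then
$(\phi,\eta\cap E(A))$ has law $\pi$. We write $x\leftrightarrow y$ if $x$ and
$y$ lie in the same cluster of $\eta$.

\begin{lemma}[Random signs]\label{L:signs}
Given $\eta$ and $(|\phi_x|)_{x\in V}$, the signs $\sig_x$ are constant on the
clusters of $\eta$, and the signs of different clusters are independent and
uniform. Moreover, $\E[|\phi_x|\mid\eta]\geq1/\ga_x$.
\end{lemma}

\begin{proof}
By (\ref{key}), the density of $(\phi,\eta)$ is proportional to
\[
\prod_xe^{-\ga_x|\phi_x|}\prod_{\{x,y\}\in\eta}
\big(e^{|\phi_x|\wedge|\phi_y|}-1\big)1_{\{\sig_x=\sig_y\}}.
\]
This proves the first claim. Given all other variables, the density of
$|\phi_x|$ at $a$ is $e^{-\ga_xa}$ times a nondecreasing function of $a$, so
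its mean is at least $1/\ga_x$.
\end{proof}

\subsection{Fluctuations}

A \emph{flow for} $f\in\R^V$ is a function $\theta$ on the edges, including
those at $\partial$, such that $\sum_e\theta_e\nabla_e\phi=\ip f\phi$ for all
$\phi\in\R^V$.

\begin{lemma}[Variance bound]\label{L:var}
If $\theta$ is a flow for $f$, then under each $\mu_S$,
\[
\E\ip f\phi^2\leq\sum_e2\theta_e^2/\beta_e^2.
\]
\end{lemma}

\begin{proof}
Contract $S$ and delete the loops. For $\beta>0$, comparing Fourier transforms
shows that
\[
e^{-\beta|a|}=\beta\int_0^\infty(2\pi s)^{-1/2}e^{-a^2/(2s)}e^{-\beta^2s/2}\,\di s.
\]
Applying this to each edge couples $\phi$ to positive variables $(s_e)$. Given
these, $\phi$ is Gaussian with density proportional to
$\exp(-\ha\sum_e(\nabla_e\phi)^2/s_e)$. By Cauchy--Schwarz,
$\ip fu^2\leq(\sum_es_e\theta_e^2)\sum_e(\nabla_eu)^2/s_e$ for all $u$. The
conditional variance of $\ip f\phi$ is therefore at most $\sum_es_e\theta_e^2$.

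By the matrix-tree theorem, the density of $(s_e)$ is proportional to
\[
\prod_ee^{-\beta_e^2s_e/2}\ \Big(\sum_{\mathcal T}\prod_{e\notin\mathcal T}s_e\Big)^{-1/2},
\]
where $\mathcal T$ runs over spanning trees. The last factor is nonincreasing
in each $s_e$, so $\E s_e\leq2/\beta_e^2$.
\end{proof}

On a torus, the spatial average of $\phi$ needs a separate argument. Let $g_n$
be the inverse of the positive semidefinite graph Laplacian of $(\Z/n\Z)^d$ on
functions with sum zero, extended by zero on constants. Let $g$ be the Green
function of the graph Laplacian on $\Z^d$. For $d\geq3$, it is standard that
$g_n(x,y)\to g(x,y)$ and $g(x,y)\leq C(1+|x-y|)^{2-d}$.

\begin{lemma}[Variance bound on the torus]\label{L:torus}
Consider the torus $(\Z/n\Z)^d$, $d\geq3$, with $N=n^d$ vertices and a constant
lightning rate $\la\geq1/N$. Under each $\mu_S$, for all $f$,
\[
\|\ip f\phi\|_2\leq\big(8\ip f{g_nf}\big)^{1/2}+C(\la N)^{-1/4}\Big|\sum_xf_x\Big|.
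\]
\end{lemma}

\begin{proof}
Let $\bar\phi:=N^{-1}\sum_x\phi_x$ and $M:=\max_x\|\phi_x\|_2<\infty$. The
gradient of $g_nf$ on $E$ is a flow for $f-N^{-1}\sum_xf_x$. By
Lemma~\ref{L:var},
\begin{equation}\label{centred}
\Big\|\ip f\phi-\bar\phi\sum_xf_x\Big\|_2^2\leq8\ip f{g_nf}.
\end{equation}
In particular $M\leq\|\bar\phi\|_2+C$. The derivative of $H$ in the direction
of the constant function one is $\la\sum_x\sig_x$. Integration by parts in this
direction and Lemma~\ref{L:signs}, applied to the contracted graph, give
\[
1=\la\sum_x\E[\sig_x\phi_y]=\la\sum_x\E[|\phi_y|;\,x\leftrightarrow y]
\]
for each $y$. By Lemma~\ref{L:signs} and Cauchy--Schwarz,
\[
\E\bar\phi^2=\frac1{N^2}\sum_{x,y}\E[|\phi_x\phi_y|;\,x\leftrightarrow y]
\leq(\la N)^{-1/2}\Big(\frac1{N^2}\sum_{x,y}\E[\phi_x^2|\phi_y|]\Big)^{1/2}
\leq C(\la N)^{-1/2}M^{3/2}.
\]
Thus $M\leq CM^{3/4}+C$, so $M\leq C$ and
$\|\bar\phi\|_2\leq C(\la N)^{-1/4}$. Now use (\ref{centred}).
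\end{proof}

Write $\Ei(u):=\sum_{e\in E}(\nabla_eu)^2$.

\begin{lemma}[Fluctuations of the signs]\label{L:parts}
Let $f,u\in\R^V$ and assume that $\ga_x\leq\ga$ whenever $u_x\neq0$. Then under
$\mu$,
\[
\Big(2\sum_xf_xu_xp_x(0)\Big)^2\leq\ga\Big(\Ei(u)+\sum_x\la_xu_x^2\Big)\E\ip f\sig^2.
\]
\end{lemma}

\begin{proof}
The derivative of $H$ in the direction $u$ is
$Y:=\sum_e\beta_e\sgn(\nabla_e\phi)\nabla_eu$. Let $\ell$ be a linear
functional such that $\ell(\phi)$ has a continuous density $q$. Differentiating
\[
\E[\sgn\ell(\phi+\eps u)]=\E\big[e^{H(\phi)-H(\phi-\eps u)}\sgn\ell(\phi)\big]
\]
at $\eps=0$ gives $\E[Y\sgn\ell(\phi)]=2q(0)\ell(u)$. Hence
$\E[Y\ip f\sig]=2\sum_xf_xu_xp_x(0)$ and
$\E Y^2=\sum_e2\beta_eq_e(0)(\nabla_eu)^2$, where $q_e$ is the density of
$\nabla_e\phi$. As in (\ref{dens}), we have $2q_e(0)\leq\ga_x$ for each
endvertex $x\in V$ of $e$. The claim follows by Cauchy--Schwarz.
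\end{proof}

\section{Infinite graphs}\label{S:inf}

\subsection{Passage to the limit}

Quantities that belong to the stationary process on $G_n$ carry a superscript
$n$. In particular, $K^n_x$ is the open cluster of $x$ at time zero.

\begin{proposition}[Limits obey the freezing rule]\label{P:limit}
Consider an approximating sequence for $G$ such that for each vertex $x$,
\begin{equation}\label{tight}
\limsup_{n\to\infty}\E[\phi^n_x(0)^2]<\infty
\quad\text{and}\quad
\lim_{k\to\infty}\limsup_{n\to\infty}\P[|K^n_x|\geq k]=0.
\end{equation}
Then every subsequence of $(\Pi^n,B^n)$ has a convergent subsequence. In every
limit $(\Pi,B)$, the $B_x$ are schedules, the law is invariant under time
shifts, and properties (i) and (iii) of Theorem~\ref{T:exist} hold. Along the
subsequence, $(\phi^n(0),O^n_0)$ converges in law to $(\phi(0),O_0)$.
\end{proposition}

\begin{proof}
Let $\Delta$ bound the degrees of $G$. For fixed $x$ and large $n$ we have
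$\la^n_x\leq1$ and $\ga^n_x\leq\ga:=\Delta/2+1$.

\emph{Step 1: compactness.} Let $L>0$ and $\eps\in(0,1)$. By
Theorem~\ref{T:stat} and (\ref{dens}), the expected number of cycles of $B^n_x$
that meet $[-L,L]$ and have half-length outside $[\eps,1/\eps]$ is
\[
\int_{a>0,\ a\notin[\eps,1/\eps]}(2L+2a)\,\big(-\di p^n_x(a)\big)
\leq(2L+2)\big(\ha\ga^2\eps+\tfrac32\eps^2\,\E[\phi^n_x(0)^2]\big).
\]
For $a>1/\eps$ we used $a\leq\eps^2a^3$ and integrated by parts. The bound
tends to zero with $\eps$, uniformly in large $n$. So the $B^n_x$ are tight,
and each limit is a.s.\ free of multiple points and unbounded in both
directions.

Pass to a convergent subsequence. By Skorokhod's theorem we may assume that the
convergence is almost sure. Each cycle of $B_x$ is then the limit of cycles of
$B^n_x$, with consecutive cycles corresponding to consecutive cycles.
Invariance under time shifts passes to the limit. A fixed time $s$ is therefore
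a.s.\ not a freezing time, and $\phi^n_x(s)\to\phi_x(s)$ a.s. Property (iii)
holds for the finite systems. Since independence is preserved under convergence
in law, it holds in the limit.

\emph{Step 2: no coincidences.} For $x\in V$, positive integers $L,k$, and
$\eps>0$, let $\Gi_n$ be the event that the following hold.
\begin{itemize}
\item[(a)] If $y$ is within distance $k$ of $x$, $e$ is an edge at $y$, and
$u\in\Pi^n_e\cap[-L,L]$, then $B^n_y\cap[u-\eps,u]=\emptyset$ and
$T^n_y\cap[u,u+\eps]=\emptyset$.
\item[(b)] Whenever $x$ freezes during $[-L,L]$, its cluster has more than $k$
vertices.
\end{itemize}
If (b) fails, then lightning strikes within distance $k$ of $x$ during
$[-L,L]$. The probability of this tends to zero.

For (a), fix $e=\{y,y'\}$. The state just before a point $u$ of $\Pi^n_e$ has
the stationary law, and the events after $u$ are independent of it. If $y$
thawed in $[u-\eps,u]$, then $|\phi^n_y(u-)|\leq\eps$. If $y$ freezes in
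$[u,u+\eps]$, then during $(u,u+\eps]$ there is a lightning strike in, or an
activation of an edge that meets, the union of $\{y,y'\}$ with the clusters
that $y$ and $y'$ had just before $u$. So for each $l\geq1$, the expected
number of offending points $u$ is, for large $n$, at most
\[
2L\big(\ga\eps+\P[|K^n_y|>l]+\P[|K^n_{y'}|>l]+2l(\Delta+1)\eps\big).
\]
By (\ref{tight}), it follows that
\begin{equation}\label{good}
\lim_{\eps\to0}\liminf_{n\to\infty}\P[\Gi_n]=1.
\end{equation}
By Fatou's lemma, a.s.\ for all $x,L,k$ there is an $\eps>0$ such that $\Gi_n$
occurs for infinitely many $n$.

\emph{Step 3: fixed times.} Fix $s$. The interval in (\ref{Odef}) is open, so
a.s.\ every edge of $O_s$ belongs to $O^n_s$ for large $n$. Conversely, suppose
that $e\in O^n_s\setminus O_s$ for infinitely many $n$. Almost surely
$s\notin\Pi_e$, so the activation times responsible for $e\in O^n_s$ converge
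to the left end of the interval in (\ref{Odef}). They thus follow a thawing
time of an endvertex of $e$ after a delay that tends to zero. By (\ref{good}),
this shows that $\P[e\in O^n_s\setminus O_s]\to0$. Hence
$(\phi^n(s),O^n_s)$ converges in law to $(\phi(s),O_s)$. By (\ref{tight}),
a.s.\ $O_s$ has no infinite cluster for any rational $s$.

\emph{Step 4: infinite clusters freeze at once.} Let $t\in\R$ and
$e=\{y,y'\}\in O_t$. Then $y$ and $y'$ have cycles with left ends $b,b'$ and
midpoints $z,z'$, and there is a $u\in\Pi_e$, such that
$b\vee b'<u<t\leq z\wedge z'$. For large $n$, the edge $e$ is therefore
activated while $y$ and $y'$ are both available in the approximating cycles.
They then freeze together. Letting $n\to\infty$ gives $z=z'$.

So all vertices of a cluster of $O_t$ have the same next freezing time
$z\geq t$, and the edges of the cluster belong to $O_s$ for all $s\in[t,z]$. If
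the cluster is infinite, then $z=t$ by Step~3.

\emph{Step 5: only infinite clusters freeze.} Let $z\in T_x$ and choose
$z^n\in T^n_x$ with $z^n\to z$. Fix $k$. Choose $L$ so that $(-L,L)$ contains
the closed cycles through $z$ of all vertices within distance $k$ of $x$. By
Step~2, there are an $\eps>0$ and a subsequence along which $\Gi_n$ holds. By
(b), along a further subsequence, $O^n_{z^n}$ contains a fixed connected graph
with $k$ vertices, one of which is $x$.

Each vertex $y$ of this graph freezes at time $z^n$. Let $b^n_y$ be the left
end of its cycle. These cycles converge to a cycle of $B_y$ with midpoint $z$
and left end $b_y$. For each edge $e=\{y,y'\}$ of the graph, (a) provides a
point $u^n\in\Pi^n_e$ with
\[
(b^n_y\vee b^n_{y'})+\eps<u^n<z^n-\eps.
\]
Hence $\Pi_e$ meets $(b_y\vee b_{y'},z)$, that is, $e\in O_z$. As $k$ is
arbitrary, the cluster of $x$ in $O_z$ is infinite.
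\end{proof}

\subsection{Existence}\label{S:exist}

Let $G$ be a transient transitive graph of degree $\Delta$, and let $g$ be the
Green function of its Laplacian. For a finite nonempty set $S$, define
\[
\Ri(S):=|S|^{-2}\sum_{x,y\in S}g(x,y).
\]

\begin{proof}[Proof of Theorems~\ref{T:exist} and \ref{T:torus}]
For $G=\Z^d$ we use the tori of Theorem~\ref{T:torus}. For other graphs, let
$G_n$ be the subgraph induced by the ball $V_n$ of radius $n$ around $o$, and
let $\la^n_x$ be half the number of edges from $x$ to the complement of $V_n$.
We claim that in both cases, for each finitely supported $f\geq0$,
\begin{equation}\label{IR}
\limsup_{n\to\infty}\ \sup_S\int\ip f\phi^2\,\di\mu^n_S\leq8\ip f{gf}.
\end{equation}
For tori this follows from Lemma~\ref{L:torus}. In the second case, $H$ is the
energy for the graph $G$ with the complement of $V_n$ contracted to $\partial$
and all weights equal to $\ha$. Let $g_{V_n}\leq g$ be the Green function with
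zero boundary conditions outside $V_n$. Then Lemma~\ref{L:var}, applied to the
flow $\nabla(g_{V_n}f)$, gives the bound $8\ip f{g_{V_n}f}$.

Taking $f=1_{\{x\}}$ in (\ref{IR}) yields the first condition in (\ref{tight}).
Next let $f$ be the uniform distribution on a finite set $S_0$. If
$S\supset S_0$, then under $\mu^n_S$ the common value on $S$ is $\ip f\phi$.
So for large $n$ we have $v^n(S)\leq9\Ri(S_0)$ for all $S\supset S_0$. By
Lemma~\ref{L:tail}, for any finite family $\mathcal S$ of finite nonempty sets,
\begin{equation}\label{captail}
\limsup_{n\to\infty}\P\big[K^n_x\supset S_0\text{ for some }S_0\in\mathcal S\big]
\leq4\Delta\max_{S_0\in\mathcal S}\Ri(S_0)^{1/2}.
\end{equation}

We apply this to the connected sets of $k$ vertices that contain $x$. Let $P$
be the transition matrix of simple random walk, so that
$g=\Delta^{-1}\sum_jP^j$. By transitivity and Cauchy--Schwarz,
$P^j(x,y)\leq P^{2\lfloor j/2\rfloor}(o,o)$, which is summable in $j$. Also,
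$P^j(x,y)=0$ if $j$ is smaller than the distance from $x$ to $y$. Hence
$g(x,y)\to0$ uniformly as this distance tends to infinity. Since degrees are
bounded, it follows that $\sup_{|S|=k}\Ri(S)\to0$ as $k\to\infty$. This gives
the second condition in (\ref{tight}).

Proposition~\ref{P:limit} now proves everything except invariance under the
automorphisms of $\Z^d$. These induce automorphisms of the tori, which preserve
the laws of the stationary processes, so the limit is invariant too.
\end{proof}

\subsection{Critical behaviour}\label{S:crit}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
We work along the convergent subsequence. By Proposition~\ref{P:limit} and
(\ref{tight}), the cluster $K$ is a.s.\ finite, and $K^n_0$ converges in law to
$K$ as a random element of the countable set of finite subsets of $\Z^d$. By
(\ref{dens}) and (\ref{IR}), we have $c\leq p^n_0(a)\leq C$ for $|a|\leq1$ and
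large $n$. The law of $\phi_0(0)$ is symmetric and has a density, which obeys
the same bounds.

(i) If freezing is suspended at time zero, then $e=\{x,y\}$ is open at time $h$
if and only if $\Pi_e$ meets $(-(\phi_x(0)\wedge\phi_y(0)),h]$. The conditional
law of $O_0$ given $\phi(0)$ is the same as under $\pi$, because the edge
probabilities are continuous in $\phi$. Together with property (iii) of
Theorem~\ref{T:exist}, this shows that given $\phi(0)$, the edges are open at
time $h$ independently with probabilities $1-e^{-m^+_e(\phi(0)+h)}$. Since
$\la_n\to0$, formula (\ref{shift}) gives
\[
\P[K^h=S]=\lim_{n\to\infty}\P[K^n_0=S]\,r^n_h(S)
\]
for each finite connected set $S\ni0$. By (\ref{sumrule}), the sum of
$\P[K^n_0=S]\,r^n_h(S)$ over $|S|\leq k$ differs from $\P[\phi^n_0(0)>h]$ by at
most $\P[|K^n_0|>k]$. Letting $n$ and then $k$ tend to infinity, we find that
$\P[0<|K^h|<\infty]=\P[\phi_0(0)>h]$. We subtract this from
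$\P[K^h\neq\emptyset]=\P[\phi_0(0)\geq-h]$ to obtain (i).

(ii) Write $X_R:=|K\cap\La_R|$ and $X^n_R:=|K^n_0\cap\La_R|$. On the torus, let
$W:=\sum_{x\in\La_{2R}}\phi_x$. By (\ref{IR}) and log-concavity, for large $n$,
\[
\E W^j\leq CR^{j(d+2)/2}\qquad(j=2,4).
\]
For each cluster $S$ of $\eta$, let $a_S:=\sum_{x\in S\cap\La_{2R}}|\phi_x|$.
By Lemma~\ref{L:signs}, $W$ is the sum of the $a_S$ with independent random
signs, and $\E[a_S\mid\eta]\geq c|S\cap\La_{2R}|$. Jensen's inequality and
translation invariance give, for $j=2,4$,
\[
\E W^j\geq\E\sum_Sa_S^j\geq c\,\E\sum_S|S\cap\La_{2R}|^j
\geq c\,|\La_R|\,\E(X^n_R)^{j-1}.
\]
Letting $n\to\infty$, we get
\begin{equation}\label{moments}
\E X_R\leq CR^2\quad\text{and}\quad\E X_R^3\leq CR^{d+4}.
\end{equation}

For the lower bound, apply Lemma~\ref{L:parts} with $f=1_{\La_R}$ and
$u_x=1\wedge(2-|x|_\infty/R)^+$. We have $\Ei(u)\leq CR^{d-2}$ and $\la_n\to0$,
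so $\E\ip f\sig^2\geq cR^{d+2}$ for large $n$. By Lemma~\ref{L:signs},
$\E[\sig_x\sig_y]=\P[x\leftrightarrow y]=2\P[y\in K^n_x]$, and hence
$\E\ip f\sig^2\leq2|\La_R|\,\E X^n_{2R}$. Thus $\E X_{2R}\geq cR^2$ for all
$R\geq1$, which proves (ii).

(iii) For a nonnegative random variable $Y$, H\"older's inequality gives
\begin{equation}\label{Holder}
\P[Y>0]\geq(\E Y)^{3/2}(\E Y^3)^{-1/2}.
\end{equation}
By (ii), there is an integer $l=l(d)$ such that $Y:=X_{lR}-X_R$ has mean at
least $R^2$. Then (\ref{moments}) and (\ref{Holder}) give the first bound. The
decay of $g$ implies $\Ri(S)\leq Ck^{-(d-2)/d}$ whenever $|S|=k$, so the second
bound follows from (\ref{captail}).

(iv) If $K\not\subset\La_R$, then $K$ contains a set $S=\{x_0,\ldots,x_R\}$
with $|x_j|_\infty=j$. For $d=3$,
\[
\Ri(S)\leq CR^{-2}\sum_{i,j=0}^R(1+|i-j|)^{-1}\leq CR^{-1}\log R,
\]
and (\ref{captail}) gives the bound on $\P[K\not\subset\La_R]$. By Markov's
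inequality,
\[
\P[|K|\geq k]\leq\P[K\not\subset\La_R]+k^{-1}\E X_R
\leq CR^{-1/2}(\log R)^{1/2}+CR^2/k.
\]
Choosing $R$ of order $k^{2/5}(\log k)^{1/5}$ proves the upper bound on the
volume. Summing it, we find that for every $R$,
\[
\E[X_R;\,X_R<k]\leq\E[|K|\wedge k]\leq Ck^{4/5}(\log k)^{2/5}.
\]
Now take $R:=\lceil lk^{2/5}(\log k)^{1/5}\rceil$ with $l$ a large constant. By
(ii), $Y:=X_R1_{\{X_R\geq k\}}$ has mean at least $cR^2$. By (\ref{moments})
and (\ref{Holder}), $\P[|K|\geq k]\geq cR^{-1/2}$, which is the lower bound.
\end{proof}

\subsection{Recurrent graphs}\label{S:rec}

\begin{proof}[Proof of Proposition~\ref{P:rec}]
By Theorem~\ref{T:stat}, the vertex $x$ freezes at rate $p_x(0)$. If $u_x=1$,
then Lemma~\ref{L:parts} with $f=1_{\{x\}}$ gives
\begin{equation}\label{MW}
4p_x(0)^2\leq\ga\Big(\Ei(u)+\sum_y\la_yu_y^2\Big).
\end{equation}
On a recurrent graph there are finitely supported $u$ with $u_x=1$ and $\Ei(u)$
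arbitrarily small. For each such $u$, the last sum tends to zero along an
approximating sequence, and we can take $\ga=\Delta/2+1$ for large $n$. This
proves the first claim.

On the two-dimensional torus, take $x=0$, $r:=\la^{-1/4}$ and
$u_y:=(1-\log(1+|y|)/\log r)^+$. Then $\Ei(u)\leq C/\log r$ and
$\la\sum_yu_y^2\leq C\la^{1/2}$, so (\ref{MW}) gives the upper bound.

For the lower bound, take a square of side $\lfloor1/\la\rfloor$ that contains
the origin. Effective resistances in this square are at most $C\log(1/\la)$. By
convexity, there is a unit flow from the origin to the uniform distribution on
the square with $\sum_{e\in E}\theta_e^2\leq C\log(1/\la)$. Continue it to
$\partial$. The edges at $\partial$ contribute
$2\la^{-2}\lfloor1/\la\rfloor^{-2}\leq8$ to the sum in Lemma~\ref{L:var}. Hence
$\E\phi_0^2\leq C\log(1/\la)$, and (\ref{dens}) completes the proof.
\end{proof}

\end{document}
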